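\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newcommand{\mr}{\mathbb{R}}
\newcommand{\dd}{{\rm d}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}

\begin{document}

\title{On the formation of Maxwellian tails in a gas of hard spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A solution of the spatially homogeneous Boltzmann equation for hard spheres which starts below a Maxwellian is known to lie, at positive times, between two Maxwellians of different temperatures. We close this gap for isotropic solutions. For every $t>0$ we show that $f(t,v)=\exp(-(\delta(t)+o(1))|v|^2)$ as $|v|\to\infty$, where $\delta$ is nonincreasing and semiconcave. At every time at which the left derivative of $\delta$ is negative, $\delta$ is differentiable and
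$$f(t,v)\sim 8\pi^{-5/2}\delta(t)^{3/2}|\delta'(t)|\,|v|\,e^{-\delta(t)|v|^2},$$
so that the energy of a molecule has a gamma-like tail. For compactly supported data these times include an interval $(0,t_1)$. The main auxiliary result is a lower bound for $\partial_t^2\log f$.
\end{abstract}

\section{Introduction}

The velocity density $f(t,v)$, $v\in\mr^3$, of a spatially homogeneous gas of hard spheres solves the Boltzmann equation
\begin{equation}\label{BE}
\partial_t f=Q_+(f)-\nu f,\qquad f(0,\cdot)=f_0,
\end{equation}
where
$$Q_+(f)(v):=\int_{\mr^3}\int_{S^2}|v-v_*|f(v')f(v_*')\,\sigma(\dd\omega)\,\dd v_*,\qquad \nu(t,v):=\int_{\mr^3}|v-v_*|f(t,v_*)\,\dd v_*.$$
Here $\sigma$ is the uniform probability measure on the unit sphere, and $v'$ and $v_*'$ are the vectors $(v+v_*\pm|v-v_*|\omega)/2$. As $t\to\infty$, the solution converges to a multiple of a Maxwellian. For isotropic data this Maxwellian is one of the densities $\cM_q(v):=(q/\pi)^{3/2}e^{-q|v|^2}$. The convergence is not uniform in the sense of ratios, and it says nothing about the fastest molecules at a given time.

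Krook and Wu \cite{KW} asked in 1976 how the Maxwellian tail is formed. They and Bobylev \cite{B75} found one explicit solution for a model in which the collision rate does not depend on $|v-v_*|$. The extensive work on such models that followed is surveyed in \cite{B88,Ernst}. It relies on closed equations for the moments or the Fourier transform, which hard spheres do not have.

For hard spheres the known results are bounds. Carleman \cite{Car} proved a lower bound of order $\exp(-|v|^{2+\varepsilon})$ for isotropic solutions, and Pulvirenti and Wennberg \cite{PW} obtained a Maxwellian lower bound. Bobylev \cite{B97} showed that Gaussian moments propagate, and Gamba, Panferov and Villani \cite{GPV} derived a pointwise Maxwellian upper bound. Later developments, including kernels without angular cutoff, can be found in \cite{ACGM,Fou,IMS}. Thus, if $f_0$ lies below a Maxwellian, then
$$ce^{-K|v|^2}\le f(t,v)\le Ce^{-p|v|^2}$$
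for $t>0$, with unrelated constants $p<K$. To our knowledge it has remained open whether $|v|^{-2}\log f(t,v)$ has a limit as $|v|\to\infty$, and no asymptotic equivalent of $f(t,v)$ is known for any hard-sphere solution at positive times out of equilibrium. We address both questions in the isotropic setting of Carleman and of Krook and Wu.

\section{Main results}

Put
$$\delta(t):=\sup\Big\{q:\int_{\mr^3}e^{q|v|^2}f(t,v)\,\dd v<\infty\Big\},\qquad t\ge0.$$
Up to a normalization, $1/\delta(t)$ is the tail temperature of \cite{B88}. Throughout the paper $f_0$ is nonnegative, depends on $|v|$ only, does not vanish almost everywhere, and satisfies
\begin{equation}\label{ass}
\delta(0)\in(0,\infty]\quad\text{and}\quad \sup_v e^{q|v|^2}f_0(v)<\infty\ \text{ for all }q<\delta(0).
\end{equation}
Compactly supported bounded data are allowed. By $f$ we mean the unique solution that conserves mass and energy \cite{MW}, in the version given by Duhamel's formula. It is isotropic by uniqueness.

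The first result says that the exponents in the upper and lower bounds can be matched at all times.

\begin{thm}\label{T1}
For every $t>0$ we have $0<\delta(t)<\infty$ and
\begin{equation}\label{log}
\lim_{|v|\to\infty}\frac{\log f(t,v)}{|v|^2}=-\delta(t).
\end{equation}
The function $\delta$ is nonincreasing. For each $t_*>0$ there is $C$ such that $\delta(t)-Ct^2$ is concave on $[t_*,\infty)$.
\end{thm}

In particular, $\delta$ has one-sided derivatives $\delta'_+\le\delta'_-\le0$ on $(0,\infty)$, and they agree outside a countable set. Denote by
$$\cT:=\{t>0:\delta'_-(t)<0\}$$
the set of times at which the tail is heating up. Our principal result gives the precise asymptotics at all these times.

\begin{thm}\label{T2}
(a) The set $\cT$ is open, $\delta$ is continuously differentiable on $\cT$, and for every $t\in\cT$
\begin{equation}\label{main}
f(t,v)\ \sim\ \frac{8}{\pi}\,|\delta'(t)|\,|v|\,\cM_{\delta(t)}(v),\qquad |v|\to\infty.
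\end{equation}

\noindent (b) If $\delta'(t)$ exists and equals $0$, then $\int_{|v|\le r}e^{\delta(t)|v|^2}f(t,v)\,\dd v=o(r^4)$ as $r\to\infty$.
\end{thm}

Under \eqref{main} the integral in (b) is of exact order $r^4$. So (b) is an averaged form of \eqref{main} with zero amplitude. Next, we show that $\cT$ is nonempty whenever the initial tail is colder than the equilibrium. Put $\delta_{\rm eq}:=3\int f_0\,\dd v\big/\big(2\int|v|^2f_0\,\dd v\big)$.

\begin{thm}\label{T3}
(a) We have $\delta(0+)=\delta(0)$ and $\delta(\infty)\le\delta_{\rm eq}$. Consequently, $\int_{\cT}|\delta'(t)|\,\dd t\ge\delta(0)-\delta_{\rm eq}$.

\noindent (b) If $f_0(v)=0$ for $|v|^2>R$, then there are $t_1>0$ and $C$ such that
$$\delta'_-(t)\le-\frac1{Rt}+C<0,\qquad 0<t<t_1.$$
Hence \eqref{main} holds for all $t\in(0,t_1)$.
\end{thm}

\begin{rem}
Let $\int f_0\,\dd v=1$ and let $V_t$ have density $f(t,\cdot)$. By \eqref{main}, for $t\in\cT$,
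$$\mathbb{P}\{|V_t|^2>x\}\sim16\pi^{-3/2}\delta(t)^{1/2}|\delta'(t)|\,xe^{-\delta(t)x},\qquad x\to\infty.$$
This is a gamma-like tail in the sense of Buraczewski, Dyszewski, Iksanov and Marynych \cite{BDIM}, who studied the equation $X\overset{d}{=}AX+B$. Our proof has parallels with their paper, which uses two devices. First, following Grey \cite{Grey}, they construct a majorant that the recursion preserves, and they iterate a one-step estimate until the constant in the tail reaches its fixed point. Secondly, when $A$ has a suitable beta distribution, they solve the equation at the level of transforms and read off a gamma factor.

The energy of a molecule after a collision is a random fraction of the sum of two energies, so \eqref{BE} is a nonlinear relative of their recursion. We construct a majorant in Proposition \ref{P1}. We solve the equation for the transform, which here is nonlinear and of order $3/2$, in Lemma \ref{L3}. A one-step estimate, with a beta$(3/2,3/2)$ distribution, is iterated in Section \ref{S7}.
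\end{rem}

\begin{rem}
Several other ideas have precedents. Balancing the time derivative against the gain term is the formal argument of van Dongen and Ernst \cite{vDE} for the coagulation equation. Niethammer and Vel\'azquez \cite{NV} derived a limiting convolution equation of the type met in Lemma \ref{L3} for self-similar coagulation profiles, and solved it for kernels close to a constant. Proposition \ref{P1} is in the spirit of the Aronson--B\'enilan estimate \cite{AB}. Rescaling and convexity were used by Caffarelli and Friedman \cite{CF} to prove differentiability of a blow-up surface. The penalization in Lemma \ref{L3} is Ekeland's \cite{Eke}.
\end{rem}

\begin{rem}
Anisotropic solutions are not covered. At times outside $\cT$ we prove only \eqref{log} and Theorem \ref{T2}(b). We do not know whether $\cT=(0,\infty)$ for compactly supported data.
\end{rem}

Section \ref{S3} contains examples. In Section \ref{S4} we prove the convexity estimate on which the rest of the paper depends. Theorems \ref{T1} and \ref{T3} are proved in Section \ref{S5}. An averaged version of \eqref{main} is obtained in Section \ref{S6}, and the proof of Theorem \ref{T2} is completed in Section \ref{S7}.

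\section{Illustrating examples}\label{S3}

\begin{ex}
Let $f_0$ be the indicator of the unit ball. Then $\delta(0)=\infty$ and $\delta_{\rm eq}=5/2$. Relation \eqref{main} holds for all small $t>0$, and $\delta(t)\ge\log(1/t)-C$ for such $t$. If instead $f_0(v)=|v|^2e^{-|v|^2}$, then $\delta(0)=1$ and $\delta_{\rm eq}=3/5$. So \eqref{main} holds on an open set of times, over which $\delta$ drops by at least $2/5$.
\end{ex}

\begin{ex}
If $f_0=\cM_q$, then $\delta\equiv q$, the set $\cT$ is empty, and the factor $|v|$ is absent. Thus some restriction on $t$ is needed in Theorem \ref{T2}(a).
\end{ex}

\begin{ex}
This example is not covered by our theorems and serves only for comparison. If $|v-v_*|$ is replaced by $1$ in \eqref{BE}, the solution found in \cite{B75,KW} is
$$f(t,v)=\Big(\frac{5T-3}{2T}+\frac{1-T}{2T^2}|v|^2\Big)\cM_{1/(2T)}(v),\qquad T=1-e^{-t/6}\ge\frac35.$$
Here $\delta=1/(2T)$ and $f(t,v)\sim6|\delta'(t)||v|^2\cM_{\delta(t)}(v)$. The constant $6$ is $1/{\rm B}(2,2)$, where ${\rm B}$ is the beta function, while $8/\pi$ in \eqref{main} is $1/{\rm B}(3/2,3/2)$. So for hard spheres the analogue of this special behaviour holds for all the data we consider.
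\end{ex}

\section{A convexity estimate in time}\label{S4}

From now on $x=|v|^2$, and we write $f(t,x)$ and $\nu(t,x)$. The letters $c$ and $C$ denote positive constants that may change from line to line, and $\asymp$ means that the ratio of the two sides lies between two such constants.

In the variable $x$ the gain term takes the classical form
\begin{equation}\label{gain}
Q_+(f)(x)=\frac{2\pi}{\sqrt x}\iint_{y+z>x}\min(x,y,z,y+z-x)^{1/2}f(y)f(z)\,\dd y\,\dd z,
\end{equation}
where $y,z>0$. To check this, put $x_*=|v_*|^2$ and let $\zeta$ be the cosine of the angle between $v$ and $v_*$. Then $\dd v_*=\pi\sqrt{x_*}\,\dd x_*\dd\zeta$. Under $\sigma$, the energy $y=|v'|^2$ is uniform on the interval $\{yz>xx_*\zeta^2\}$, where $z=x+x_*-y$. This interval has length $|v+v_*||v-v_*|$. The integral of $1/|v+v_*|$ over the admissible $\zeta$ equals $2\min(x,x_*,y,z)^{1/2}/\sqrt{xx_*}$, which gives \eqref{gain}.

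We write $Q_+(f,g)$ for the associated symmetric bilinear form. By conservation of energy in collisions,
\begin{equation}\label{maxw}
Q_+(e^{-q\,\cdot})(x)=e^{-qx}\int_{\mr^3}|v-v_*|e^{-q|v_*|^2}\dd v_*\asymp(1+\sqrt x)e^{-qx},
\end{equation}
locally uniformly in $q>0$.

We use the following published results on \eqref{BE}. All three apply under \eqref{ass}.
\begin{itemize}
\item[(F1)] There are $C_0,p>0$ such that $f(t,x)\le C_0e^{-px}$ for all $t\ge0$ \cite{GPV}.
\item[(F2)] For each $t_*>0$ there are $c,K>0$ such that $f(t,x)\ge ce^{-Kx}$ for all $t\ge t_*$ \cite{PW}.
\item[(F3)] As $t\to\infty$, $f(t,\cdot)$ converges in $L^1(\mr^3)$ to $(\int f_0\,\dd v)\cM_{\delta_{\rm eq}}$ \cite{Mou}.
\end{itemize}
The first two are stated in the literature for almost every velocity. They imply $\nu\asymp1+\sqrt x$. Inserting them into Duhamel's formula and using \eqref{maxw} shows that they hold for every $x>0$, after a change of constants.

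By (F1), \eqref{maxw} and dominated convergence, $f(t,x)$ is twice continuously differentiable in $t$, and both derivatives are $O(e^{-px/2})$ uniformly in $t$. Hence
\begin{equation}\label{nu}
|\partial_t^j\nu(t,x)|\le C(1+\sqrt x),\qquad j=0,1,2,\quad t\ge0.
\end{equation}
For $t>0$ put
$$\Theta(t,x):=\frac{Q_+(f(t,\cdot))(x)}{f(t,x)}=\partial_t\log f(t,x)+\nu(t,x).$$

\begin{lem}\label{L1}
Let $\varphi,\psi,\mu$ be nonnegative measurable functions on $[0,S]\times(0,\infty)$, with $\varphi$ and $\psi$ continuously differentiable in the first variable. Let $\kappa>0$. Assume that $\varphi(0,\cdot)\le\psi(0,\cdot)$, that $\varphi\le Ce^{-qx}$ for some $q>0$, and that
$$\partial_s\varphi+\mu\varphi\le\kappa Q_+(\varphi),\qquad\partial_s\psi+\mu\psi\ge\kappa Q_+(\psi).$$
Then $\varphi\le\psi$.
\end{lem}

\begin{proof}
Put $\rho:=(\varphi-\psi)^+\le\varphi$. Since $\varphi(y)\varphi(z)-\psi(y)\psi(z)\le\varphi(y)\rho(z)+\rho(y)\varphi(z)$, we have
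$$\rho(s,x)\le2\kappa\int_0^sQ_+(\varphi,\rho)(s',x)\,\dd s'.$$
Fix $n\ge1$ and put $q_k:=q(1-k/(2n))$ for $0\le k\le n$. We have $(1+\sqrt x)e^{-q_kx}\le C\sqrt n\,e^{-q_{k+1}x}$. By \eqref{maxw} and induction on $k$,
$$\rho(s,x)\le C\,\frac{(C\sqrt n\,s)^k}{k!}\,e^{-q_kx},$$
with $C$ independent of $k$ and $n$. Take $k=n$ and let $n\to\infty$.
\end{proof}

For $\Lambda>0$ consider the Maxwellians
\begin{equation}\label{E}
E(s,x):=C_0\exp\big(\Lambda s-(p-\Lambda s)x\big),\qquad0\le\Lambda s\le\min(1,p/2).
\end{equation}
They satisfy $\partial_sE=\Lambda(1+x)E$. By \eqref{maxw}, they also satisfy $Q_+(E)\le C_1(1+x)E$, where $C_1$ depends only on $C_0$ and $p$.

\begin{prop}\label{P1}
For each $t_*>0$ there is $C$ such that, for all $t\ge t_*$ and $x>0$,
\begin{equation}\label{conv}
\partial_t^2\log f(t,x)\ge-C(1+x),\qquad|\partial_t\log f(t,x)|\le C(1+x),\qquad\Theta(t,x)\le C(1+x).
\end{equation}
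\end{prop}

\begin{proof}
For $0<h\le1/2$ put $\kappa_\pm:=1\pm h$. By \eqref{nu} and Taylor's formula there is $C_2$ such that
\begin{equation}\label{loss}
\tfrac12\sum_\pm\kappa_\pm\nu(t'+\kappa_\pm s,x)\le\nu(t'+s,x)+C_2h^2(1+x),\qquad t'\ge0,\quad0\le s\le1.
\end{equation}
Take $\Lambda:=eC_1+C_2$ in \eqref{E} and $S:=\min(1,t_*/2,1/\Lambda,p/(2\Lambda))$. Fix $t\ge t_*$ and put $t':=t-S>0$. For $s\in[0,S]$ define
$$f_\pm(s,x):=f(t'+\kappa_\pm s,x),\qquad\psi:=f_+^\alpha f_-^\alpha E^{h^2},\qquad\alpha:=(1-h^2)/2.$$
The three exponents add up to $1$. By \eqref{BE}, \eqref{loss} and the choice of $\Lambda$,
$$\partial_s\log\psi+\nu(t'+s,x)\ge\alpha\kappa_+\frac{Q_+(f_+)}{f_+}+\alpha\kappa_-\frac{Q_+(f_-)}{f_-}+h^2e\,\frac{Q_+(E)}{E}.$$
Apply the inequality between the weighted arithmetic and geometric means, and then H\"older's inequality in \eqref{gain}. The right-hand side is seen to be at least
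$$(1-h^2)^\alpha e^{h^2}\,\frac{Q_+(f_+)^\alpha Q_+(f_-)^\alpha Q_+(E)^{h^2}}{\psi}\ge\frac{Q_+(\psi)}{\psi}.$$
Also, $\psi(0,\cdot)\ge f(t',\cdot)$ by (F1). Lemma \ref{L1} now gives $f(t,x)\le\psi(S,x)$, that is,
$$\log f(t,x)\le\frac{1-h^2}{2}\big(\log f(t+hS,x)+\log f(t-hS,x)\big)+h^2\log E(S,x).$$
Letting $h\to0$ we obtain
$$\frac{S^2}2\,\partial_t^2\log f(t,x)\ge\log f(t,x)-\log E(S,x).$$
The right-hand side is at least $-C(1+x)$ by (F2). This is the first inequality.

On $[t_*/2,\infty)$ the functions $t\mapsto(1+x)^{-1}\log f(t,x)$ are uniformly bounded, and their second derivatives are uniformly bounded below. Hence their first derivatives are uniformly bounded on $[t_*,\infty)$. The bound for $\Theta$ follows from \eqref{nu}.
\end{proof}

\section{Proofs of Theorems \ref{T1} and \ref{T3}}\label{S5}

Put $M_j(t,q):=\int_0^\infty x^je^{qx}f(t,x)\,\dd x$ for $j\ge0$. These integrals are finite for $q<\delta(t)$ and infinite for $q>\delta(t)$.

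\begin{proof}[Proof of Theorem \ref{T1}]
By (F1) and (F2), $0<\delta(t)<\infty$ for $t>0$. Discarding the gain term in \eqref{BE} gives
\begin{equation}\label{mono}
f(s,x)\le f(t,x)e^{C(t-s)(1+\sqrt x)},\qquad0\le s\le t,
\end{equation}
so $\delta$ is nonincreasing.

\smallskip\noindent{\sc Upper bound.} Let $0<q<\delta(t)$. By \eqref{mono}, $\sup_{s\le t}M_0(s,q)<\infty$. By \eqref{gain}, $Q_+(f(s,\cdot))(x)\le2\pi e^{-qx}M_0(s,q)^2$. Discarding the loss term and using \eqref{ass}, we get $f(t,x)\le Ce^{-qx}$.

\smallskip\noindent{\sc Lower bound.} Put $\Phi(x):=\int_x^\infty f(t,y)\,\dd y$. The last inequality in \eqref{conv} and formula \eqref{gain} yield
\begin{equation}\label{super}
f(t,x)\ge cx^{-3/2}\Phi(y)\Phi(z)\qquad\text{if }x,y,z\ge1\text{ and }y+z\ge x+1.
\end{equation}
Take $y=m+2$ and $z=n+2$, and integrate over $x\in[m+n+2,m+n+3]$. The numbers $\lambda_n:=-\log\Phi(n+2)$ then satisfy
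\begin{equation}\label{sub}
\lambda_{m+n}\le\lambda_m+\lambda_n+C\log(m+n),\qquad m,n\ge1.
\end{equation}
De Bruijn and Erd\H{o}s \cite{dBE} proved that $\lambda_n/n$ has a limit whenever $\lambda_{m+n}\le\lambda_m+\lambda_n+\phi(m+n)$ with $\phi$ positive, increasing and $\int_1^\infty\phi(x)x^{-2}\dd x<\infty$. Since $\Phi$ is monotone, $-x^{-1}\log\Phi(x)$ has the same limit, which must be $\delta(t)$. Now \eqref{super} with $y=x$ and $z=1$ completes the proof of \eqref{log}.

Finally, by \eqref{conv}, the functions $t\mapsto-x^{-1}\log f(t,x)-Ct^2$, $x\ge1$, are concave on $[t_*,\infty)$. So is their limit $\delta(t)-Ct^2$.
\end{proof}

Put $a_\pm(t):=-\delta'_\pm(t)$, so that $0\le a_-\le a_+$. When concave functions converge, the limit points of their derivatives lie between the one-sided derivatives of the limit \cite[Theorem 24.5]{Roc}. Since $\nu=O(\sqrt x)$, we obtain for every $t_0>0$
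\begin{equation}\label{slope}
a_-(t_0)\le\liminf_{t\to t_0,\,x\to\infty}\frac{\Theta(t,x)}x\le\limsup_{t\to t_0,\,x\to\infty}\frac{\Theta(t,x)}x\le a_+(t_0).
\end{equation}

\begin{proof}[Proof of Theorem \ref{T3}]
(a) Let $0<q<\delta(0)$. In \eqref{E} replace $p$ by $q$ and $C_0$ by $\sup_xe^{qx}f_0(x)$, and take $\Lambda=C_1$. Lemma \ref{L1} gives $f(s,\cdot)\le E(s,\cdot)$ for small $s$. Hence $\delta(0+)\ge q$, and so $\delta(0+)=\delta(0)$.

The constant in \eqref{sub} is uniform in $t\ge1$. Applying \eqref{sub} along the sequence $2^kn$ gives
$$\delta(t)\le\frac{\lambda_n+C\log(2n)}{n}.$$
Let $t\to\infty$, using (F3), and then $n\to\infty$. This gives $\delta(\infty)\le\delta_{\rm eq}$. The last claim follows because $\delta$ is locally Lipschitz on $(0,\infty)$.

(b) Let $\kappa=e^\varepsilon$ with $0<\varepsilon\le1$. The function $\psi(s,x):=f(\kappa s,x)$ solves $\partial_s\psi+\mu\psi=\kappa Q_+(\psi)$ with $\mu(s,x):=\kappa\nu(\kappa s,x)$. By \eqref{nu}, there is $C_3$ such that $\mu-\nu\le C_3\varepsilon(1+x)$ for $s\le1$.

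Fix $t<t_1:=\min(1,1/(C_3(1+R)))$. For $s\in[0,t]$ put
$$\xi(s):=1-C_3(t-s)\in(0,1],\qquad\eta(s):=\frac{\xi(0)}R-C_3s>0,\qquad\varphi:=fe^{\varepsilon(\eta x-\xi)}.$$
The assumption on the support gives $\varphi(0,\cdot)\le f_0$. Since $y+z>x$ in \eqref{gain},
$$\partial_s\varphi+\mu\varphi\le e^{\varepsilon(\eta x-\xi)}Q_+(f)\le e^{\varepsilon\xi}Q_+(\varphi)\le\kappa Q_+(\varphi).$$
For small $\varepsilon$, Lemma \ref{L1} applies and gives $\delta(e^\varepsilon t)\le\delta(t)-\varepsilon\eta(t)$. Therefore
$$\delta'_+(t)\le-\frac{\eta(t)}t=-\frac1{Rt}+C_3\Big(1+\frac1R\Big)<0.$$
By semiconcavity, $\delta'_-(t)=\lim_{s\uparrow t}\delta'_+(s)$ obeys the same bound.
\end{proof}

\section{Averaged asymptotics}\label{S6}

Put $b(q):=(\pi/q)^{3/2}$. The substitution $r=y+z-x$ in \eqref{gain} gives, for $q>0$,
$$\int_0^\infty\sqrt x\,e^{qx}\Theta f\,\dd x=\iint\Omega_q(y,z)e^{q(y+z)}f(y)f(z)\,\dd y\,\dd z,$$
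where
$$\Omega_q(y,z):=2\pi\int_0^{y+z}e^{-qr}\min(r,y,z,y+z-r)^{1/2}\,\dd r.$$
We have $\Omega_q\le b(q)$. Moreover, $\Omega_q\to b(q)$ as $\min(y,z)\to\infty$, locally uniformly in $q$.

Let $J\subset(0,\infty)$ be a compact interval and put $\delta_J:=\min_J\delta$. Since $f$ is bounded, for every $\varepsilon>0$ there is $C_\varepsilon$ such that
\begin{equation}\label{lap}
(1-\varepsilon)b(q)M_0^2-C_\varepsilon M_0\le\int_0^\infty\sqrt x\,e^{qx}\Theta f\,\dd x\le b(q)M_0^2
\end{equation}
for all $t\in J$ and $\delta_J/2\le q<\delta(t)$.

\begin{lem}\label{L2}
Let $t_0\in\cT$. There are a neighbourhood $J$ of $t_0$ and $d_0>0$ such that
$$M_0(t,\delta(t)-d)\asymp d^{-3/2}\qquad\text{uniformly in }t\in J\text{ and }0<d\le d_0.$$
\end{lem}

\begin{proof}
By \eqref{slope} we can choose $J$ and $x_0$ so that $\Theta(t,x)\ge cx$ for $t\in J$ and $x\ge x_0$. Take $d_0:=\min(1,\delta_J)/2$. We omit the argument $t$.

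\smallskip\noindent{\sc Upper bound.} By (F1) and (F2), $M_0+M_{1/2}\le CM_{3/2}$. So \eqref{lap} and \eqref{conv} give $M_0^2\le C_*M_{3/2}$ for some $C_*$. Also, $M_{3/2}(q)\le\eta^{-3/2}M_0(q+\eta)$ for $\eta>0$. The numbers
$$m_k:=d^{3/2}M_0(\delta-d/2-2^{-k-1}d),\qquad k\ge0,$$
therefore satisfy $m_k^2\le C_*2^{3(k+2)/2}m_{k+1}$. They also form a bounded sequence. Hence
\begin{equation}\label{iter}
d^{3/2}M_0(\delta-d)=m_0\le\prod_{k\ge0}\big(C_*2^{3(k+2)/2}\big)^{2^{-k-1}}=2^{9/2}C_*.
\end{equation}

\smallskip\noindent{\sc Lower bound.} Let $q=\delta-d$. For $L>0$ and $s\in[0,1]$ put
$$h(x):=\exp(qx+s\min(x,L)),\qquad Y(s):=\int_0^\infty hf\,\dd x.$$
Then $c\le Y(s)<\infty$. Since $h(y+z-r)\le e^{-qr}h(y)h(z)$, formula \eqref{gain} gives $\int\sqrt x\,h\Theta f\,\dd x\le b(q)Y^2$. It follows that $\int x^{3/2}hf\,\dd x\le CY^2$. By H\"older's inequality,
$$Y'(s)\le\int xhf\,\dd x\le Y^{1/3}\Big(\int x^{3/2}hf\,\dd x\Big)^{2/3}\le CY^{5/3},$$
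with $C$ independent of $L$. So $Y(s)\le2M_0(q)$ for $s\le s_0:=\min(1,cM_0(q)^{-2/3})$. Letting $L\to\infty$ gives $q+s_0\le\delta$, that is, $s_0\le d$. Since $d<1$, this means $M_0(q)\ge cd^{-3/2}$.
\end{proof}

The next lemma identifies the solutions of the limiting equation.

\begin{lem}\label{L3}
Let $m$ be a measure on $[0,\infty)$ and put $N_j(p):=\int\xi^je^{-p\xi}m(\dd\xi)$. Suppose that, for some $a,b>0$ and all $p>0$,
$$N_0(p)\asymp p^{-3/2}\qquad\text{and}\qquad aN_{3/2}(p)=bN_0(p)^2.$$
Then $m(\dd\xi)=8a(\pi b)^{-1}\sqrt\xi\,\dd\xi$.
\end{lem}

\begin{proof}
We have $N_j(p)\le C_jp^{-j}N_0(p/2)\le C_jp^{-3/2-j}$. By convexity, $N_1(p)\ge(N_0(p)-N_0(kp))/((k-1)p)$ for $k>1$, and taking $k$ large gives $N_1(p)\ge cp^{-5/2}$. So $W:=N_0/N_1\asymp p$, and the derivative
$$V:=W'=N_0N_2/N_1^2-1$$
is continuous and bounded. We shall show that $V\equiv2/3$.

Fix $p$, and for a function $\phi$ put $[\phi]:=\int(\xi W(p)-1)\phi(\xi)e^{-p\xi}m(\dd\xi)$. Differentiating the equation gives $aN_{5/2}=2bN_0N_1$, that is, $WN_{5/2}=2N_{3/2}$. This is the first of the three identities
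$$[\xi^{3/2}]=N_{3/2}(p),\qquad[\xi]=N_1(p)V(p),\qquad\Big[\frac{1-e^{-r\xi}}r\Big]=N_1(p+r)\overline V(r),$$
where $\overline V(r):=(W(p+r)-W(p))/r$ is the mean of $V$ over $[p,p+r]$. The other two follow directly from the definitions.

Let $n(\dd r):=(2\sqrt\pi)^{-1}r^{-3/2}\dd r$ on $(0,\infty)$. Then
$$\sqrt\xi=\int(1-e^{-r\xi})\,n(\dd r),\qquad\frac23\xi^{3/2}=\int\Big(\xi-\frac{1-e^{-r\xi}}r\Big)n(\dd r),$$
and both integrands are nonnegative. Applying $[\,\cdot\,]$ to the second formula gives
$$\tfrac23N_{3/2}(p)=\int\big(N_1(p)V(p)-N_1(p+r)\overline V(r)\big)n(\dd r).$$
The first formula gives $N_{3/2}(p)=\int(N_1(p)-N_1(p+r))\,n(\dd r)$. Combining the two, we get
\begin{equation}\label{ident}
\big(V(p)-\tfrac23\big)N_{3/2}(p)=\int N_1(p+r)\big(\overline V(r)-V(p)\big)\,n(\dd r).
\end{equation}

Now fix $p_1>0$, $\eta>0$ and a sign $\iota\in\{-1,1\}$. Since $V$ is bounded, the function $\iota V(p)-\eta|\log(p/p_1)|$ attains its maximum at some $p$. At this point $\iota V(p)\ge\iota V(p_1)$, and
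$$\iota(V(p+r)-V(p))\le\eta\log(1+r/p)\le\eta r/p,\qquad r>0.$$
Hence $\i\!$the mean satisfies $\iota(\overline V(r)-V(p))\le\eta r/p$. Since $\int rN_1(p+r)\,n(\dd r)=N_{1/2}(p)/2$ and $N_{3/2}\asymp p^{-3}$, identity \eqref{ident} gives
$$\iota\big(V(p_1)-\tfrac23\big)\le\iota\big(V(p)-\tfrac23\big)\le\frac{\eta N_{1/2}(p)}{2pN_{3/2}(p)}\le C\eta.$$
As $\eta$, $\iota$ and $p_1$ are arbitrary, $V\equiv2/3$.

Thus $W=2p/3$ and $(\log N_0)'=-3/(2p)$, so $m(\dd\xi)=A\sqrt\xi\,\dd\xi$ for some $A>0$. The equation reads $2aA=bA^2\pi/4$, which determines $A$.
\end{proof}

\begin{prop}\label{P2}
Let $t_0\in\cT$ and $\delta_0:=\delta(t_0)$. Then $a_-(t_0)=a_+(t_0)=:a$. Moreover, with $A:=8a/(\pi b(\delta_0))$,
\begin{equation}\label{weak}
L^{-1/2}e^{\delta_0L\xi}f(t_0,L\xi)\,\dd\xi\ \to\ A\sqrt\xi\,\dd\xi\qquad\text{vaguely on }[0,\infty)\text{ as }L\to\infty.
\end{equation}
\end{prop}

\begin{proof}
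Write $a_\pm=a_\pm(t_0)$, $b=b(\delta_0)$ and $A_\pm:=8a_\pm/(\pi b)$. Put $\vartheta(\tau):=\max(a_-\tau,a_+\tau)$. Then $L(\delta_0-\delta(t_0+\tau/L))\to\vartheta(\tau)$ as $L\to\infty$, locally uniformly in $\tau\in\mr$.

\smallskip\noindent{\sc Step 1: passage to the limit.} Put
$$f_L(\tau,\xi):=L^{-1/2}e^{\delta_0L\xi}f(t_0+\tau/L,L\xi).$$
Then
$$\int_0^\infty\xi^je^{-p\xi}f_L(\tau,\xi)\,\dd\xi=L^{-3/2-j}M_j(t_0+\tau/L,\delta_0-p/L).$$
By Lemma \ref{L2}, these integrals stay bounded as $L\to\infty$, locally uniformly in the region $p>\vartheta(\tau)$. By \eqref{conv},
\begin{equation}\label{resc}
|\partial_\tau\log f_L|\le C(\xi+1/L),\qquad\partial_\tau^2\log f_L\ge-C(1+L\xi)/L^2.
\end{equation}
The first bound gives equicontinuity in $\tau$. So every sequence $L\to\infty$ has a subsequence along which $f_L(\tau,\xi)\dd\xi\to\mu_\tau$ vaguely for all $\tau\in\mr$, and $\mu_\tau$ is vaguely continuous in $\tau$. The integrals displayed above converge as well.

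For $p>\vartheta(\tau)$ put
$$G(\tau,p):=\int e^{-p\xi}\mu_\tau(\dd\xi),\qquad H(\tau,p):=\int\sqrt\xi\,e^{-p\xi}\mu_\tau(\dd\xi).$$
Lemma \ref{L2} gives
\begin{equation}\label{typeI}
G(\tau,p)\asymp(p-\vartheta(\tau))^{-3/2},\qquad H(\tau,p)\le C(p-\vartheta(\tau))^{-2},
\end{equation}
with constants independent of $\tau$ and $p$.

Multiply \eqref{BE} by $L^{-3}\sqrt x\,e^{(\delta_0-p/L)x}$, and integrate in $x$ and in the rescaled time $\tau$. The loss term contributes $O(L^{-3}(M_{1/2}+M_1))=O(L^{-1/2})$. The gain term is handled by \eqref{lap}. In the limit we obtain
\begin{equation}\label{limeq}
\partial_\tau H=bG^2,\qquad p>\vartheta(\tau).
\end{equation}

\smallskip\noindent{\sc Step 2: two lower bounds.} Let $a\in\{a_-,a_+\}$ and put $m_\tau(\dd\xi):=e^{-a\tau\xi}\mu_\tau(\dd\xi)$. Let $\chi\ge0$ be continuous with compact support. By the second bound in \eqref{resc}, the function $\tau\mapsto\int\chi\,\dd m_\tau$ is convex on $\mr$.

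The Laplace transform of $m_\tau$ at $d>0$ is $G(\tau,a\tau+d)$. By \eqref{typeI}, it is $\asymp d^{-3/2}$ uniformly on the half-line $\tau\le0$ if $a=a_-$, and on the half-line $\tau\ge0$ if $a=a_+$. A convex function on $\mr$ that is bounded on a half-line is monotone, and decreases towards the infinite end of that half-line. So $m_\tau$ decreases to a measure $m$ as $\tau$ tends to that end, and $m_\tau\ge m$ for all $\tau\in\mr$.

On the half-line, \eqref{limeq} gives
$$\frac{\dd}{\dd\tau}H(\tau,a\tau+d)=b\Big(\int e^{-d\xi}m_\tau(\dd\xi)\Big)^2-a\int\xi^{3/2}e^{-d\xi}m_\tau(\dd\xi).$$
The function being differentiated is bounded and the right-hand side converges, so its limit is zero. Hence $m$ satisfies the assumptions of Lemma \ref{L3}. We conclude that
\begin{equation}\label{waves}
\mu_\tau\ \ge\ \mu^\pm_\tau:=A_\pm e^{a_\pm\tau\xi}\sqrt\xi\,\dd\xi\qquad\text{for all }\tau\in\mr.
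\end{equation}

\smallskip\noindent{\sc Step 3: the slopes coincide.} Suppose that $a_-<a_+$. For $\tau<0$ and $d:=p-a_-\tau>0$, put
$$D(\tau,p):=\int\sqrt\xi\,e^{-p\xi}(\mu_\tau-\mu_\tau^-)(\dd\xi)\ge0,\qquad G_-(\tau,p):=\int e^{-p\xi}\mu^-_\tau(\dd\xi)=A_-\Gamma(3/2)d^{-3/2}.$$
Define $ID(\tau,p):=\pi^{-1/2}\int_0^\infty r^{-1/2}D(\tau,p+r)\,\dd r$. The measure $\mu_\tau$ has no atom at $0$ by \eqref{typeI}, so $G-G_-=ID$. The family $\mu^-_\tau$ also satisfies \eqref{limeq}, whence
$$\partial_\tau D=b(G^2-G_-^2)\ge2bG_-\,ID.$$
The function $Z:=d^{-3}$ satisfies the corresponding equality. Indeed, $IZ=\frac12\Gamma(5/2)d^{-5/2}$, so that $2bG_-IZ=3a_-d^{-4}=\partial_\tau Z$.

Since $A_+>A_-$, inequality \eqref{waves} shows that $\mu_{-1}-\mu^-_{-1}\ge c\sqrt\xi\,\dd\xi$ near $0$. Put $p_0:=-a_-/2$. Then, for some $\varepsilon>0$,
$$D(-1,p)\ge c(p+a_-)^{-2}\ge\varepsilon Z(-1,p),\qquad p\ge p_0.$$
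For $-1\le\tau<-1/2$ let $\rho(\tau):=\sup_{p\ge p_0}(\varepsilon-D/Z)^+\le\varepsilon$. For these $\tau$ and $p\ge p_0$ we have $d\ge a_-(-1/2-\tau)$, and $Z$ increases in $\tau$. Therefore
$$(\varepsilon Z-D)(\tau,p)\le\int_{-1}^\tau\rho(s)\,\partial_sZ(s,p)\,\dd s\le Z(\tau,p)\int_{-1}^\tau\frac{3\rho(s)}{-1/2-s}\,\dd s.$$
Gronwall's lemma gives $\rho\equiv0$. Thus $H(\tau,p_0)\ge D(\tau,p_0)\ge\varepsilon(p_0-a_-\tau)^{-3}$. As $\tau\uparrow-1/2$, this contradicts \eqref{typeI}. Hence $a_-=a_+$.

\smallskip\noindent{\sc Step 4: conclusion.} The convex functions of Step 2 are now bounded on all of $\mr$, hence constant. So $\mu_0=m=A\sqrt\xi\,\dd\xi$. This limit does not depend on the subsequence, and \eqref{weak} follows.
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{S7}

\begin{proof}[Proof of part (a)]
By Proposition \ref{P2}, $\delta$ is differentiable at each point of $\cT$. The one-sided derivatives of a semiconcave function are continuous at every point of differentiability. Hence $\cT$ is open and $\delta'$ is continuous on it.

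Fix $t_0\in\cT$, keep the notation of Proposition \ref{P2}, and put
$$g(x):=\frac{e^{\delta_0x}f(t_0,x)}{A\sqrt x}.$$
Relation \eqref{main} says that $g(x)\to1$ as $x\to\infty$. The function $g$ is bounded above and away from zero on compact subsets of $(0,\infty)$, and $\log g(x)=o(x)$ by \eqref{log}.

By \eqref{slope}, $\Theta(t_0,x)\sim ax$. In \eqref{gain} substitute $y=sX$ and $z=(1-s)X$, where $X:=x+r$. Using $\pi Ab(\delta_0)=8a$, we get
\begin{equation}\label{step}
(1+o(1))\,g(x)=\int_0^\infty\!\!\int_0^1\Big(1+\frac rx\Big)^2w\,g(sX)\,g((1-s)X)\,k(s)\,\dd s\,\gamma(\dd r).
\end{equation}
Here $k(s):=(8/\pi)\sqrt{s(1-s)}$ is the beta$(3/2,3/2)$ density, $\gamma$ is the gamma distribution with shape $3/2$ and rate $\delta_0$, and
$$w:=\min(r,x,sX,(1-s)X)^{1/2}r^{-1/2}\le1.$$
By \eqref{weak}, for every interval $U\subset[0,1]$,
\begin{equation}\label{avg}
\int_Ug(sX)k(s)\,\dd s\to\int_Uk(s)\,\dd s,\qquad X\to\infty.
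\end{equation}

\smallskip\noindent{\sc Lower bound.} Fix $\varepsilon\in(0,1/2)$ and $L>0$, and put $\theta:=\gamma([0,L])\int_\varepsilon^{1-\varepsilon}k(s)\,\dd s$. Restrict the integral in \eqref{step} to $s\in[\varepsilon,1-\varepsilon]$ and $r\le L$. For large $x$ we then have $w=1$, and both arguments of $g$ lie in $U_x:=[\varepsilon x,(1-\varepsilon/2)x]$.

Suppose that $g\ge c$ on $U_x$, where $c\in(0,1]$. The product of two numbers $g_1,g_2\ge c$ is at least $c(g_1+g_2)-c^2$. So \eqref{step} and \eqref{avg} give
\begin{equation}\label{onestep}
g(x)\ge c\,\big(\theta(2-c)-o(1)\big),\qquad x\to\infty,
\end{equation}
where the $o(1)$ does not depend on $c$.

First choose $\varepsilon$ and $L$ with $\theta\ge3/4$. There is then $x_1$ such that the right-hand side of \eqref{onestep} is at least $c$ for all $x\ge x_1$ and $c\le1/2$. Choose $c\le1/2$ with $g\ge c$ on $[\varepsilon x_1,x_1]$. If $g\ge c$ on $[\varepsilon x_1,x_2]$ for some $x_2\ge x_1$, then \eqref{onestep} extends this bound to $[\varepsilon x_1,x_2/(1-\varepsilon/2)]$. By induction, $c_*:=\liminf_{x\to\infty}g(x)>0$. Also, $c_*\le1$ by \eqref{avg}.

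Now apply \eqref{onestep} with any $c<c_*$, and let $c\uparrow c_*$ and $\theta\uparrow1$. This gives $c_*\ge c_*(2-c_*)$, so $c_*=1$.

\smallskip\noindent{\sc Upper bound.} We have $|g-1|=(g-1)+2(1-g)^+$. So the lower bound, \eqref{avg} and dominated convergence give
$$\Delta(X):=\int_0^1|g(sX)-1|\,k(s)\,\dd s\to0,\qquad X\to\infty.$$
Suppose that, for some large $x$ and some $Z\ge1$,
\begin{equation}\label{hyp}
g(z)\le Ze^{\delta_0(z-x)^+/2}\qquad\text{for all }z\ge x/2.
\end{equation}
For $s\le1/2$ put $g_1:=g(sX)$ and $g_2:=g((1-s)X)$. Then $g_2\le Ze^{\delta_0r/2}$, and so
$$g_1g_2=g_2+(g_1-1)g_2\le1+Ze^{\delta_0r/2}\big(|g_1-1|+|g_2-1|\big).$$
By the symmetry of $k$, the right-hand side of \eqref{step} is at most
$$\int_0^\infty\Big(1+\frac rx\Big)^2\big(1+2Ze^{\delta_0r/2}\Delta(x+r)\big)\gamma(\dd r).$$
Hence there is a function $\beta(x)\to0$, independent of $Z$, such that \eqref{hyp} implies
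\begin{equation}\label{upper}
g(x)\le1+Z\beta(x).
\end{equation}

Assume that $g$ is unbounded on $[1,\infty)$. For $0<\eta<\delta_0/2$ the number $Z_\eta:=\sup_{x\ge1}g(x)e^{-\eta x}$ is finite, and $Z_\eta\to\infty$ as $\eta\downarrow0$. Pick $x_\eta\ge1$ with $g(x_\eta)e^{-\eta x_\eta}\ge Z_\eta/2$. Then $g(x_\eta)\to\infty$, and so $x_\eta\to\infty$. For small $\eta$, condition \eqref{hyp} holds at $x=x_\eta$ with $Z=2g(x_\eta)$. So \eqref{upper} gives $g(x_\eta)\le1+2g(x_\eta)\beta(x_\eta)$, a contradiction.

Thus $g$ is bounded on $[1,\infty)$, and \eqref{hyp} holds with a constant $Z$ for all large $x$. Now \eqref{upper} gives $\limsup_{x\to\infty}g(x)\le1$, which proves \eqref{main}.
\end{proof}

\begin{proof}[Proof of part (b)]
Write $\delta=\delta(t)$. We claim that
\begin{equation}\label{small}
M_0(t,\delta-d)=o(d^{-3/2}),\qquad d\downarrow0.
\end{equation}
This is clear if $M_0(t,q)$ stays bounded as $q\uparrow\delta$, so suppose that it tends to infinity. By \eqref{slope}, $\Theta(t,x)=o(x)$. Hence \eqref{lap} shows that, for every $C_*>0$, the inequality $M_0^2\le C_*M_{3/2}$ holds for all $q$ close enough to $\delta$. The argument leading to \eqref{iter} then proves \eqref{small}. Finally,
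$$\int_{|v|\le r}e^{\delta|v|^2}f(t,v)\,\dd v=2\pi\int_0^{r^2}\sqrt x\,e^{\delta x}f(t,x)\,\dd x\le2\pi e\,r\,M_0(t,\delta-r^{-2})=o(r^4).\qedhere$$
\end{proof}

\end{document}
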